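# Parabolic unique continuation beyond Lipschitz–$C^{1/3}$ coefficients, and the sharp modulus of continuity in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koch and Tataru proved strong unique continuation for parabolic equations whose leading coefficients are Lipschitz in space and $C^{1/3}$ in time. They asked whether the exponent $1/3$ is optimal. We extend their theorem to coefficients that are log-Lipschitz in space and have modulus $r^{1/3}\log^{2/3}(1/r)$ in time, up to a part of bounded variation. We also allow gradient potentials in scale-invariant mixed-norm spaces, and potentials in weak $L^{n/2}$. Counterexamples show that both exponents, $1/3$ and $2/3$, are sharp in every dimension $n\ge2$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and connected. On $(0,T)\times\Omega$ consider
$$\partial_tu+\operatorname{div}(g\nabla u)=Vu+W_1\cdot\nabla u+\operatorname{div}(W_2u),\tag{1.1}$$
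where $g$ is real and symmetric, with $\Lambda^{-1}\le g\le\Lambda$. The other coefficients may be complex. Solutions are weak solutions in $C([0,T);L^2_{loc})\cap L^2_{loc}([0,T);H^1_{loc})$.

We write $L^pL^q=L^p_tL^q_x$, $W=|W_1|+|W_2|$ and $Q_j=\{2^{-j-1}<t<2^{-j}\}$. We say that $u(0)$ *vanishes to infinite order* at $x_*$ if $\|u(0)\|_{L^2(B(x_*,r))}=O(r^m)$ for every $m$. The question is whether this forces $u(0)\equiv0$.

### Previous results

For bounded lower-order terms, the answer is yes when $g$ is Lipschitz in $x$ and $C^{1/2}$ in $t$ [EF, AV, EFV]. The strongest variable-coefficient result known to us is that of Koch and Tataru [KT, Theorem 2]. For $n\ge 3$ it assumes
$$g\in \mathrm{Lip}_x\cap C_t^{1/3},\qquad \|V\|_{L^1L^\infty+L^\infty L^{n/2}}\ll1,\qquad \sum_j\|W\|_{L^{n+2}(Q_j)}<\infty .$$
They leave the optimality of $1/3$ open, and they note that they are unable to use mixed norms for $W$.

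Jeong, Lee and Ryu [JLR] later allowed small $V\in L^\infty L^{n/2,\infty}$ when $g=I$ and $W=0$. For the elliptic equation $\operatorname{div}(g\nabla u)=0$, Jeznach [J] reached log-Lipschitz coefficients. This is essentially sharp by Mandache's examples [M].

### New results

Put $\operatorname{lg}r=\log(e+1/r)$. Fix $(p,q)$ with $2/p+n/q=n/2$, where $q=\infty$ if $n=1$, $q\in[6,\infty)$ is arbitrary if $n=2$, and $q=2n/(n-2)$ if $n\ge3$. Set
$$\mathcal V=L^\infty L^{n/2,\infty}\quad(n\ge3),\qquad \mathcal V=L^{(p/2)'}L^{(q/2)'}\quad(n\le2).$$
Our hypotheses are the following.

**(G)** There are a constant $M$ and a positive measure $\mu$ on $(0,T)$ with $\int\operatorname{lg}t\,d\mu<\infty$ such that, for $t\le t'$,
$$|g(t,x)-g(t',x')|\le M|x-x'|\operatorname{lg}|x-x'|+M(t'-t)^{1/3}\operatorname{lg}^{2/3}(t'-t)+\mu([t,t']).$$

**(V)** $V=V'+V''$, with $V'\in L^1L^\infty$ and $\|V''\|_{\mathcal V}\le\varepsilon_0$.

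**(W)** $W\le W_a+W_b+W_c$, with nonnegative $W_a\in L^2L^\infty$, $W_b\in L^\infty L^{n+1}$ and $W_c\in L^{n+2}_{t,x}$.

**Theorem 1.** *There is $\varepsilon_0=\varepsilon_0(n,q,\Lambda)>0$ with the following property. Let $u$ solve (1.1) under (G), (V), (W). Then $u(0)\equiv0$ in $\Omega$ in each of these cases:*

*(a) $u(0)$ vanishes on a nonempty open set;*

*(b) $u(0)$ vanishes to infinite order at a point, and*
$$\sum_j\|W_c\|_{L^{n+2}(Q_j)}^{(n+2)/(n+1)}<\infty.\tag{1.2}$$

By the local energy inequality, (b) also covers vanishing to infinite order in space-time. Theorem 1 weakens each hypothesis of [KT, Theorem 2]. In particular, $g$ need not be Lipschitz in space, and it may jump in time.

It also covers the scale-invariant classes
$$W\in L^{p_0}L^{q_0},\qquad \frac2{p_0}+\frac n{q_0}=1,\qquad n+2\le q_0\le\infty.$$
In case (b) one requires $\sum m_j^{p_0'}<\infty$, where $m_j=\|W\|_{L^{p_0}L^{q_0}(Q_j)}$. This is automatic for $q_0=\infty$. For $q_0<\infty$, cut $W(t)$ on $Q_j$ at height $m_j^{p_0'/2}(\|W(t)\|_{q_0}/m_j)^{p_0/2}$. The lower part $W_a$ and the upper part $W_c$ satisfy
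$$\|W_a\|^2_{L^2L^\infty(Q_j)}\le m_j^{p_0'},\qquad \|W_c\|_{L^{n+2}(Q_j)}^{(n+2)/(n+1)}\le m_j^{p_0'}.$$
For case (a), make the same cut once on the whole cylinder.

**Theorem 2.** *Let $n\ge2$ and $\beta>2/3$. There is a uniformly elliptic real symmetric matrix $g=g(t)$, independent of $x$, with*
$$|g(t)-g(t')|\le C|t-t'|^{1/3}\operatorname{lg}^\beta|t-t'|,$$
*for which the following hold near the origin.*

*(a) Equation (1.1) has a complex solution with $V=0$, $W_2=0$ and $W_1\in L^2L^\infty$, such that $u(0,x)=0$ for $x_1\ge0$ and $0\in\operatorname{supp}u(0)$.*

*(b) If $\beta>1$, it has a real classical solution with $W_2=0$ and real continuous $V,W_1$, such that $u=0$ for $x_1\ge0$ and $0\in\operatorname{supp}u(t)$ for every $t$.*

Thus the power $2/3$ in (G) cannot be increased. The Hölder exponent $1/3$ cannot be decreased, even for weak unique continuation with real bounded lower-order terms.

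We do not treat the critical classes with $q_0<n+2$, or the range $2/3<\beta\le1$ for bounded lower-order terms. We also do not subsume the variant [KT, Theorem 1], which allows certain singularities as $t\to0$. That variant still requires local $\mathrm{Lip}_x\cap C^{1/3}_t$ regularity for $t>0$.

### Method

We use the general scheme of [KT]: convex weights, localization, reduction to the Hermite operator, and Wolff's lemma. The main new ingredient is a weight adapted by a stopping time to an arbitrary small measure in time. It absorbs the $L^2L^\infty$ drift and the jumps of $g$, and it leaves Wolff's lemma available for the rest of $W$.

The logarithms are gained by an Osgood-type iteration, in the spirit of [J]. The counterexamples glue exact solutions, in the tradition of Pliś, Cohen and Hörmander (see [H]).

## 2. The flat estimate and Wolff's lemma

In Sections 2–4, constants in $\lesssim$ depend only on $n$ and $q$. We use variables $(s,y)\in\mathbb R\times\mathbb R^n$, a large integer $N$, and $H=-\Delta+|y|^2$.

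A *test function* has compact support in $s$ and satisfies $\varphi\in L^\infty L^2$ and $\nabla\varphi,\,y\varphi\in L^2$. For a norm $Y$ we put $\|f\|_{Y^*}=\sup|\langle f,\varphi\rangle|/\|\varphi\|_Y$, the supremum being over test functions.

Let $S_0=L^\infty L^2\cap L^pL^q$, with $L^q$ replaced by the Lorentz space $L^{q,2}$ when $n\ge3$. Put $r=2(n+2)/n$. Interpolation and Sobolev's inequality give
$$\|v\|_{L^r}+\|v\|_{L^{2(n+1)/n}L^{2(n+1)/(n-1)}}\lesssim\|v\|_{S_0}\lesssim\|v\|_{L^\infty L^2}+\|\nabla v\|_2.\tag{2.1}$$
If the supports of the $v_m$ have bounded overlap, then
$$\Big\|\sum v_m\Big\|_{S_0}^2\lesssim\sum\|v_m\|_{S_0}^2.\tag{2.2}$$
This follows from $p,q\ge2$ and $\|f\|_{L^{q,2}}^2\approx\int_0^\infty\lambda\,|\{|f|>\lambda\}|^{2/q}d\lambda$.

We use the flat Carleman estimate, for Schwartz functions $v$:
$$\|v\|_{S_0}\lesssim\|(\partial_s+H-\lambda)v\|_{S_0^*},\qquad\lambda\in\tfrac12+\mathbb Z.\tag{2.3}$$
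With Lebesgue spaces this is the theorem of Escauriaza and Vega [EV], in the form [KT, (5.2)]. For $n\ge3$, the bound $L^2L^{q',2}\to L^2L^{q,2}$ for the inverse operator is contained in [JLR, Theorem 1.1].

The two remaining Lorentz bounds follow as in [KT, §5]. Let $\Pi_m$ be the eigenprojections of $H$. The Lorentz endpoint Strichartz estimate [KeT, Theorem 10.1] for $e^{isH}$ gives $\|\Pi_m\|_{L^2\to L^{q,2}}\lesssim1$. The convolution kernel $K(s)$ of the inverse therefore satisfies
$$\|K(s)f\|_{L^{q,2}}\lesssim\sum_me^{-|s||m-\lambda|}\|\Pi_mf\|_2 .$$
Hilbert's inequality yields the bound $L^1L^2\to L^2L^{q,2}$. Duality and time reversal yield $L^2L^{q',2}\to L^\infty L^2$.

**Wolff's lemma** [W, Lemma 1]. *Let $\mathfrak m$ be a nonzero finite positive measure with compact support in $\mathbb R^d$, and let $\mathcal C\subset\mathbb R^d$ be compact and convex. There are $\xi_l\in\mathcal C$ and disjoint convex sets $E_l$ such that $E_l$ carries at least half the mass of $e^{\xi_l\cdot z}d\mathfrak m(z)$, and $\sum|E_l|^{-1}\ge c_d|\mathcal C|$.*

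To include gradients, define
$$\|v\|_{X_0}=\|v\|_{S_0}+\inf\{\|G_1\|_2+\|G_2\|_{S_0}:\ |\nabla v|\le G_1+\sqrt N\,G_2\}.$$

**Lemma 2.1.** *Let $v\in C_c^\infty$ be supported in an $s$-interval of length $O(1)$ and in $|y|\lesssim\sqrt N$. For real $\lambda$ with $|\lambda|\lesssim N$,*
$$\|v\|_{X_0}\lesssim\|(\pm\partial_s+H-\lambda)v\|_{X_0^*}+\|v\|_2.$$

*Proof.* We may take the plus sign. Changing $\lambda$ by $O(1)$, we may also assume $\lambda\in\frac12+\mathbb Z$. Let $f=(\partial_s+H-\lambda)v$.

Let $\Pi$ be a smooth Fourier cutoff in $y$ at scale $\sqrt N$, whose symbol equals $1$ for $|\xi|^2\le2|\lambda|$. Since
$$\big||y|^2-|y'|^2\big|\le|y-y'|^2+2|y'||y-y'|,$$
we have $\|[|y|^2,\Pi]v\|_{L^1L^2}\lesssim\|v\|_2$. Moreover $\Pi:S_0\to X_0$ is bounded, so $\|\Pi f\|_{S_0^*}\lesssim\|f\|_{X_0^*}$. Bernstein's inequality and (2.3) give the required bound for $\Pi v$.

For $z=(1-\Pi)v$ we have $\langle(H-\lambda)z,z\rangle\ge\frac12\|\nabla z\|^2$ at each time. The energy identity and (2.1) give
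$$\|z\|_{X_0}^2\lesssim\|z\|^2_{L^\infty L^2}+\|\nabla z\|_2^2\lesssim(\|f\|_{X_0^*}+\|v\|_2)\|z\|_{X_0}.\qquad\square$$

## 3. A Carleman estimate adapted to a measure

### The weight

Let $\delta>0$ be small, and let $\nu$ be a positive measure on $\mathbb R$ with $\nu(\mathbb R)\le\delta^2/12$. Call a half-open dyadic interval $I$ *heavy* if $|I|\le1$ and $N|I|\nu(I)>\delta$.

Heavy intervals have length bounded below. The minimal ones are disjoint and satisfy $\sum|I|^{-1}\le N\nu(\mathbb R)/\delta$. Define
$$\rho(s)=\min\Big\{1,\ \min_{I\text{ minimal heavy}}\big(|I|+\delta\operatorname{dist}(s,I)\big)\Big\}.$$
Then $|\rho'|\le\delta$, and
$$\int_{\rho<1}\rho^{-2}\le(1+2/\delta)\sum|I|^{-1}\le N/4.$$

Let $\mathcal J$ be the partition of $\mathbb R$ into maximal dyadic intervals $J$ with $|J|\le\min(1,2\inf_J\rho)$. On $J$ we have $\rho\approx|J|$. If $|J|<1$, maximality gives $\rho\le(1+2\delta)|J|<1$ on $J$. Consequently
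$$\sum_{|J|<1}|J|^{-1}\le N/2,\qquad\rho\ge1/N,\qquad N|J|\nu(J)\le16\delta.\tag{3.1}$$
For the last inequality, note that otherwise a quarter of $J$ would be heavy, which would force $\inf_J\rho\le|J|/4$.

Define $h$, up to a constant, by
$$h'(-\infty)=N+\tfrac12,\qquad h''=\sum_{|J|<1}|J|^{-2}1_J.$$
Then $N\le h'\le2N$. Each $|J|^{-1}$ is an integer, so $h'\in\frac12+\mathbb Z$ on every $J$ of length $1$.

### Norms and operators

Put
$$\mathcal Dv=|\nabla v|+(|y|+\sqrt N)|v|,\qquad\mathcal F=\{|y|>4\sqrt N\},\qquad\|v\|_S^2=\sum_{J\in\mathcal J}\|1_Jv\|_{S_0}^2,$$
$$\|v\|_X=\|v\|_S+\|1_{\mathcal F}\mathcal Dv\|_2+\inf\{\|G_1\|_2+\|G_2\|_S:\ \mathcal Dv\le G_1+\sqrt N\,G_2\}.$$
Hölder's inequality on each $J$, together with $\rho N\ge1$, gives
$$\|v\|_E:=\|(\rho N)^{-1/2}\mathcal Dv\|_2\lesssim\|v\|_X.\tag{3.2}$$
By duality,
$$\|f_0+\operatorname{div}f_1\|_{X^*}\lesssim\|\rho^{1/2}f_0\|_2+\|(\rho N)^{1/2}f_1\|_2.\tag{3.3}$$

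Call a real function $a\in C_c^\infty$ *admissible* if it is supported in $|y|\lesssim\sqrt N$ and
$$|a|\lesssim\delta,\qquad|a|+|\partial_sa|+\sqrt N|\nabla a|\lesssim\frac\delta{\rho^2N}.$$
For an admissible symmetric matrix $a$, vector $b$ and scalar $c$, let
$$L=\partial_s+H-h'-\operatorname{div}(a\nabla)+\sqrt N\,b\cdot\nabla+Nc.$$

**Proposition 3.1.** *If $\delta$ is small enough, then*
$$\|v\|_X\lesssim\|Lv\|_{X^*}$$
*for all compactly supported $v\in L^2H^1$ with $Lv\in L^1L^2+L^2H^{-1}$. The constant is independent of $N$, $\nu$ and $\delta$.*

*Proof.* By mollification, and by taking real and imaginary parts, assume that $v$ is smooth and real. Write
$$\gamma=I+a,\qquad \beta=\sqrt Nb,\qquad U=|y|^2-h'+Nc.$$

**Step 1: the $L^2$ estimate.** Split $L=A+B$, where $A=-\operatorname{div}(\gamma\nabla)+U$ and $B=\partial_s+\beta\cdot\nabla$. Integration by parts gives
$$2\langle Av,Bv\rangle=-\int(BU+U\operatorname{div}\beta)v^2-\int(B\gamma+\gamma\operatorname{div}\beta)\nabla v\cdot\nabla v+2\int\gamma^{jk}\partial_k\beta^l\,\partial_jv\,\partial_lv.$$
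By admissibility, this is at least
$$\int h''v^2-C\delta\int\rho^{-2}\big(v^2+N^{-1}|\nabla v|^2\big).$$
At each time, $\|\mathcal Dv\|^2\lesssim N\|v\|^2+\|Av\|\|v\|$. Since $\rho N\ge1$, we obtain
$$\|Av\|_2^2+\int h''v^2\le\|Lv\|_2^2+C\delta\big(\|\rho^{-1}v\|_2^2+\|Av\|_2^2\big).$$

If $|J|<1$, then $h''\approx\rho^{-2}$ on $J$.

If $|J|=1$, then $|a|+|c|\lesssim\delta/N$ on $J$. By the min-max principle, each eigenvalue $m\in\mathbb Z$ of $H$ is within $C\delta(1+m/N)$ of the corresponding eigenvalue of $A+h'$. Since $h'\in\frac12+\mathbb Z$ and $h'\le2N$, it follows that $\|Av\|\ge\frac14\|v\|$ at these times.

Absorbing the error gives $\|\rho^{-1}v\|_2\lesssim\|Lv\|_2$. Apply this to $\rho^{1/2}v$ and use $|\rho'|\le\delta$:
$$\|\rho^{-1/2}v\|_2\lesssim\|\rho^{1/2}Lv\|_2.\tag{3.4}$$

**Step 2: localization.** We claim that
$$\|v\|_X\lesssim\|Lv\|_{X^*}+\|\rho^{-1/2}v\|_2,\tag{3.5}$$
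and that the same holds for the transpose $L^t$. The proof does not use the sign of $\partial_s$. The additional term $\operatorname{div}\beta=O(\rho^{-1})$ in $L^t$ is covered by (3.3).

Choose a smooth partition $\sum\chi^2=1$ of bounded overlap, with
$$|\partial_s\chi|\lesssim\rho^{-1},\qquad|\nabla\chi|\lesssim(\rho\sqrt N)^{-1}\le\sqrt N.$$
Each $\chi$ is supported over a doubled interval $2J$ and is of one of two types:

- *outer:* supported in $|y|\ge2\sqrt N$;
- *inner:* supported in $|y|\le3\sqrt N$ and in a ball of radius $|J|\sqrt N$.

By (2.2), $\|\sum\chi\varphi_\chi\|_X^2\lesssim\sum\|\varphi_\chi\|_X^2$. Hence
$$\|v\|_X^2\lesssim\sum\|\chi v\|_X^2,\qquad\sum\|\chi f\|_{X^*}^2\lesssim\|f\|_{X^*}^2.$$
We have
$$[L,\chi]v=(B\chi)v-\operatorname{div}(v\gamma\nabla\chi)-\gamma\nabla\chi\cdot\nabla v,$$
so (3.3) gives $\sum\|[L,\chi]v\|_{X^*}^2\lesssim\|v\|_E^2$. Also $\sum\|\chi v\|_E^2\lesssim\|v\|_E^2$. We now show that each $z=\chi v$ satisfies
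$$\|z\|_X\lesssim\|Lz\|_{X^*}+\|z\|_E.\tag{3.6}$$

For an outer piece, $U\ge|y|^2/4$ on the support. The energy identity and (2.1) give
$$\|z\|_X^2\lesssim\|z\|_{L^\infty L^2}^2+\|\mathcal Dz\|_2^2\lesssim\|Lz\|_{X^*}\|z\|_X.$$

For an inner piece, freeze $a,b,c,h'$ at a point $(s_0,y_0)$ of the support. The oscillations of $a,b,c$ and $h'/N$ on the support are $O((\rho N)^{-1})$. By (3.3), the resulting error is $O(\|z\|_E)$ in $X^*$.

Next define $\tilde y$ by
$$y=y_0+\beta_0(s-s_0)+\gamma_0^{1/2}(\tilde y-y_0).$$
On the support, $|y-\tilde y|\lesssim(\rho\sqrt N)^{-1}$. Hence $|\tilde y|\lesssim\sqrt N$ and $\big||y|^2-|\tilde y|^2\big|\lesssim\rho^{-1}$. Replacing $|y|^2$ by $|\tilde y|^2$ therefore costs another $O(\|z\|_E)$.

In the variables $(s,\tilde y)$ the operator is now $\partial_s+H-\lambda$, with $|\lambda|\lesssim N$. This change of variables preserves $X_0$ up to constants. For functions supported in $2J\times\{|y|\le3\sqrt N\}$, the norms $X$ and $X_0$ are equivalent, and so are their duals. Lemma 2.1 proves (3.6).

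Summing over $\chi$ gives (3.6) for $v$ itself. Finally, pairing $Lv$ with $v/(\rho N)$ gives
$$\|v\|_E^2\lesssim\|\rho^{-1/2}v\|_2^2+\|Lv\|_{X^*}\|v\|_X.$$
Young's inequality now yields (3.5).

**Step 3: duality.** By (3.4) and the Hahn–Banach theorem, there is $w\in L^2$ with
$$L^tw=\rho^{-1}v,\qquad\|\rho^{-1/2}w\|_2\lesssim\|\rho^{-1/2}v\|_2.$$
By interior parabolic regularity, $w$ is locally in the energy class.

Let $\zeta_R$ be a standard cutoff in $(s,y)$ at scale $R$. The commutator $[L^t,\zeta_R]w$ has the form $f_0+\operatorname{div}f_1$, with $f_0,f_1\to0$ in $L^2$ as $R\to\infty$. So (3.5) for $L^t$, together with (3.3), gives
$$\limsup_{R\to\infty}\|\zeta_Rw\|_X\lesssim\|\rho^{-1/2}v\|_2.$$
For large $R$ we have $\|\rho^{-1/2}v\|_2^2=\langle Lv,\zeta_Rw\rangle$. Thus $\|\rho^{-1/2}v\|_2\lesssim\|Lv\|_{X^*}$. Insert this in (3.5). $\square$

## 4. A three-time inequality

Assume (G), (V), (W). By (G), the limit $g(0,x):=g(0+,x)$ exists. For $x_0\in\Omega$ and $\sigma\ge0$, put
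$$|x|_0=|g(0,x_0)^{-1/2}(x-x_0)|,\qquad\mathcal H_R(t)=\big\|e^{-|x|_0^2/8t}\,u(t-\sigma)\big\|_{L^2(|x|_0<R)}.$$

**Proposition 4.1.** *Let $K\subset\Omega$ be compact. There are $R,\kappa,C>0$, depending on $K$, the coefficients and $u$, with the following property. Let $x_0\in K$, let $N\ge C$ be an integer, and let $0<t_0<t_1\le\kappa$ and $0\le\sigma\le t_0$. Suppose*
$$Nt_1\log^2\frac N{t_1}\le\kappa,\qquad\sum_i\|W_c\|^{(n+2)/(n+1)}_{L^{n+2}(t+\sigma\in[t_0,t_1]\cap[e^{-4i-4},e^{-4i}])}\le\kappa.\tag{4.1}$$
*Then, for $t_0\le t\le t_1$,*
$$\mathcal H_R(t)\le Ce^{2N}(t/t_1)^{N/4}\Big(1+(t_1/t_0)^{N/2}\mathcal H_{2R}(t_0)\Big).\tag{4.2}$$

*Proof.* We choose $\delta=\delta(n,q)$ first, then $\varepsilon_0$ and $R$, and finally $\kappa$.

**Step 1: change of variables.** By an affine change in $x$, assume $x_0=0$ and $g(0,0)=I$. Shift time by $\sigma$. On $[t_0,t_1]\times B_{2R}$ we may then assume
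$$|g-I|\le\delta,\qquad\|V'\|_{L^1L^\infty}+\|V''\|_{\mathcal V}\le\delta.$$
Set all potentials equal to zero outside this cylinder.

Let $\zeta\in C_c^\infty(B_{2R})$ equal $1$ on $B_R$. Then $\zeta u$ solves (1.1) with the additional source
$$\operatorname{div}(ug\nabla\zeta)+g\nabla u\cdot\nabla\zeta-u(W_1+W_2)\cdot\nabla\zeta.\tag{4.3}$$
By (2.1) and (W), this is $f_0+\operatorname{div}f_1$, with $f_0,f_1$ supported in $R\le|x|\le2R$ and bounded in $L^2$ by $C$.

Put
$$t=e^{-4s},\qquad x=2\sqrt t\,y,\qquad w=e^{-ns-|y|^2/2}\zeta u.$$
Replace $V$ by $4tV$, and multiply each gradient potential by $2\sqrt t$, keeping the same names. Scale-invariant norms are preserved. With $D=\nabla+y$, the equation becomes
$$(\partial_s+H)w-D\cdot\big((g-I)Dw\big)+Vw+W_1\cdot Dw+D\cdot(W_2w)=f,\tag{4.4}$$
where $f$ comes from (4.3). It holds for $s\in\Sigma=[s_1,s_0]$, where $t_l=e^{-4s_l}$.

**Step 2: the measure $\nu$.** Let $I_i=[i,i+1)$ and $\tau_i=e^{12-4i}$. Put
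$$W_\sharp=W_b1_{W_b>\sqrt N},\qquad W_\flat=W_c+W_b1_{W_b\le\sqrt N}.$$
In the new variables, $\int W_b^{n+1}dy\le Ct^{1/2}$. Therefore
$$\iint_{I_i\times\mathbb R^n}\Big(W_b^{n+2}1_{W_b\le\sqrt N}+(\sqrt NW_\sharp)^{(n+2)/2}\Big)\le C(N\tau_i)^{1/2}.\tag{4.5}$$
For small $\kappa$ it follows that
$$\|W_\sharp\|_{L^{2(n+1)}L^{n+1}}+\sqrt N\|W_\sharp\|_{L^{(n+2)/2}}\le\delta.\tag{4.6}$$

Define
$$\eta_i=\big(\delta^{-1}\|W_\flat\|_{L^{n+2}(I_i)}\big)^{(n+2)/(n+1)},\qquad\kappa_i=(N\tau_i)^{1/2}\log(N/\tau_i).$$
If $\operatorname{dist}(I_i,\Sigma)\le3$, set
$$\epsilon_i=\delta^{-1}(1+M)^2\kappa_i+M\tau_i^{1/4}+\mu((0,\tau_i])+\sum_{|l-i|\le3}\eta_l.$$
Otherwise set $\epsilon_i=0$. Let
$$\nu=\sum\epsilon_i1_{I_i}\,ds+\tilde\mu,$$
where $\tilde\mu$ is the image on $\Sigma$ of $\mu|_{[t_0-\sigma,t_1-\sigma]}$.

By (4.1), (4.5) and $\int\operatorname{lg}t\,d\mu<\infty$, we have $\nu(\mathbb R)\le\delta^2/12$ for small $\kappa$. Construct $\rho$ and $h$ as in Section 3, with $h(s_1)=0$. By (3.1),
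$$\epsilon_i\lesssim\min\big(\delta,\ \delta/(\rho^2N)\big)\quad\text{on }I_i.\tag{4.7}$$
We also include the density $\|W_a(s)\|_\infty^2\,ds$ in $\nu$ when making this construction. Its mass tends to zero with $\kappa$, so the same bounds hold.

**Step 3: smoothing $g$.** On $\Sigma\times\{|y|\le5\sqrt N\}$, condition (G) gives $|g-I|\lesssim\epsilon_i$ over $I_i$.

A cell of size $\rho\times\rho\sqrt N$ in $(s,y)$ has size $O(\rho t)\times O(\rho\sqrt{Nt})$ in $(t,x)$. Since $\rho\ge1/N$, the oscillation of $g$ on such a cell is at most a constant times
$$M\rho\kappa_i+\frac{M(\rho^2N\kappa_i)^{2/3}}{\rho N}+\frac\delta{\rho N}\lesssim\frac\delta{\rho N}.\tag{4.8}$$
Here we used (3.1) for $\tilde\mu$, and then (4.7). This is where the powers of the logarithms in (G) enter.

Extend $g-I$ beyond each end of $\Sigma$ independently of $s$. Cut it off in a unit neighborhood of $\Sigma$, and between $|y|=4\sqrt N$ and $5\sqrt N$. The cutoffs add $O(\rho\epsilon_i)$ to the oscillation, so (4.8) persists.

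Average sample values of this function with a smooth partition of unity adapted to the cells. This gives an admissible symmetric matrix $a$. On the support of $w$, the error $e=g-I-a$ satisfies
$$|e|\lesssim\delta(\rho N)^{-1}+\delta1_{\mathcal F}.\tag{4.9}$$

**Step 4: Wolff's argument.** Fix $\theta\in C_c^\infty((s_1,s_0))$, and put
$$v_0=e^h\theta w,\qquad Z_0=1_{\mathcal F^c}W_\flat\mathcal Dv_0,\qquad m_i=\|Z_0\|_{L^{r'}(I_i)}.$$
Choose a residue class $\mathcal I$ modulo $5$ with $\sum_{\mathcal I}m_i^2\ge\frac15\sum m_i^2$. Discard from $\mathcal I$ the indices with $m_i=0$. Let $\tilde I_i=[i-1,i+2]$ and $\tilde\eta_i=\eta_{i-1}+\eta_i+\eta_{i+1}$.

Take smooth cutoffs with values in $[0,1]$ as follows:

- $\chi_0=1$ on $[0,1]$, with support in $(-1,2)$;
- $\chi_1=1$ on $[-1,2]$, with support in $(-2,3)$;
- $\chi_2=1$ on $B_4$, with support in $B_5$.

Consider the weights
$$k=\chi_2(y/\sqrt N)\sum_{i\in\mathcal I}\chi_1(s-i)\Big[\tilde\eta_iN\big(2\chi_0(s-i)-1\big)+\alpha_i(s-i)+\beta_i\cdot y\Big],$$
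with parameters $|\alpha_i|\le\tilde\eta_iN/6$ and $|\beta_i|\le\tilde\eta_i\sqrt N/8$.

On $\mathcal F^c$ we have $k\ge0$ over $\bigcup_{\mathcal I}I_i$, and $k\le0$ outside $\bigcup_{\mathcal I}\tilde I_i$. Hence, for every choice of the parameters,
$$\sum_l\|e^kZ_0\|^2_{L^{r'}(I_l)}\lesssim\sum_{i\in\mathcal I}\|e^kZ_0\|^2_{L^{r'}(\tilde I_i)}.\tag{4.10}$$

For each $i\in\mathcal I$, apply Wolff's lemma in $\mathbb R^{n+1}$ to the measure
$$1_{\tilde I_i}\big(e^{2\tilde\eta_iN\chi_0(s-i)}Z_0\big)^{r'}ds\,dy.$$
Take for $\mathcal C$ the set of allowed vectors $r'(\alpha_i,\beta_i)$. Its volume is comparable to $\tilde\eta_i^{\,n+1}N^{(n+2)/2}$.

Intersect the resulting sets with $\tilde I_i\times\mathcal F^c$. They are disjoint, so one of them, say $E_i$, satisfies
$$|E_i|\int_{E_i}W_\flat^{n+2}\lesssim|\mathcal C|^{-1}\|W_\flat\|^{n+2}_{L^{n+2}(\tilde I_i)}\lesssim\delta^{n+2}N^{-(n+2)/2}.$$
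Fix the corresponding $(\alpha_i,\beta_i)$. Hölder's inequality gives
$$\sqrt N\|W_\flat\|_{L^{(n+2)/2}(E_i)}\lesssim\delta.$$
We also have $\|W_\flat\|_{L^{n+2}(I_l)}\le\delta$ for every $l$.

Let $v=e^kv_0$ and $Z=1_{\mathcal F^c}W_\flat\mathcal Dv$. Since $|\nabla k|\lesssim\sqrt N$, we have $Z\approx e^kZ_0$. If $\mathcal Dv\le G_1+\sqrt NG_2$, then concentration on $E_i$ gives
$$\|Z\|_{L^{r'}(\tilde I_i)}\lesssim\|Z\|_{L^{r'}(E_i)}\lesssim\delta\big(\|G_1\|_{L^2(\tilde I_i)}+\|G_2\|_{L^r(\tilde I_i)}\big).$$
By (4.10) and (2.1),
$$\Big(\sum_l\|Z\|^2_{L^{r'}(I_l)}\Big)^{1/2}\lesssim\delta\|v\|_X.\tag{4.11}$$

**Step 5: absorption.** Over $I_i$, the derivatives of $k$ of order at most two satisfy $|\partial_s^l\partial_y^\alpha k|\lesssim\epsilon_iN^{1-|\alpha|/2}$. In particular $|k|\le N$. Put $\omega=y-\nabla k$, and define
$$\sqrt Nb=2\nabla k-2a\omega,\qquad Nc=-\partial_sk-|\nabla k|^2-a\omega\cdot\omega.$$
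By (4.7), $b$ and $c$ are admissible, and $|\Delta k-\operatorname{div}(a\omega)|\lesssim\delta/\rho$.

Conjugating (4.4) gives
$$Lv=\mathcal R+e^{h+k}(\theta'w+\theta f),$$
where
$$|\langle\mathcal R,\varphi\rangle|\lesssim\int|e|\,\mathcal Dv\,\mathcal D\varphi+\int(\delta\rho^{-1}+|V|)|v||\varphi|+\int W\big(|\varphi|\mathcal Dv+|v|\mathcal D\varphi\big).$$
The first two integrals are $O(\delta)\|v\|_X\|\varphi\|_X$. This follows from (4.9), (3.2), and Hölder's inequality on each $J$ (in Lorentz spaces for $V''$ when $n\ge3$).

In the last integral use $W\le W_a+W_\sharp+W_\flat$, and split each $\mathcal D$-factor as $G_1+\sqrt NG_2$.

- *The part $W_a$.* Since $\|W_a(s)\|_\infty^2ds\le\nu$, (3.1) gives
$$\|W_a\|_{L^2L^\infty(J)}+\sqrt N\|W_a\|_{L^1L^\infty(J)}\le\nu(J)^{1/2}+(N|J|\nu(J))^{1/2}\lesssim\delta^{1/2}.$$
The first norm controls the $G_1$ terms, and the second controls the $G_2$ terms.

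- *The part $W_\sharp$.* The two norms in (4.6) play the same roles, by (2.1).

- *The part $W_\flat$.* On $\mathcal F$ use Hölder's inequality with exponents $(n+2,2,r)$. On $\mathcal F^c$, if $\mathcal D\varphi\le G_1+\sqrt NG_2$, the integrand is at most $Z(|\varphi|+G_2)+W_\flat|v|G_1$. Use (4.11) for the first term and the same Hölder inequality for the second.

Summing by Cauchy–Schwarz gives $\|\mathcal R\|_{X^*}\lesssim\delta^{1/2}\|v\|_X$. For small $\delta$, Proposition 3.1 therefore yields
$$\|v\|_X\lesssim\|e^{h+k}\theta'w\|_{L^1L^2}+\|e^{h+k}\theta f\|_{X^*}.$$

On $\Sigma$ we have $(t_1/t)^{N/4}\le e^h\le(t_1/t)^{N/2}$. For $|x|\ge R$ and small $\kappa$,
$$e^he^{-|x|^2/8t}\le e^{Nt_1/2t-R^2/8t}\le e^{-R^2/16t}.$$
This absorbs any fixed power of $N/t\le t^{-2}$. By (3.3), the term with $f$ is at most $Ce^N$. Thus
$$\|e^h\theta w\|_{L^\infty L^2}\le Ce^{2N}\big(1+\|e^h\theta'w\|_{L^1L^2}\big).$$
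This inequality no longer involves $k$. Let $\theta\to1_\Sigma$ with monotone transitions at the two ends. Since
$$\|w(s)\|_{L^2_y}=2^{-n/2}\|e^{-|x|^2/8t}\zeta u\|_{L^2_x},$$
we obtain (4.2). $\square$

## 5. Proof of Theorem 1

Let $x_*$ be a point of the open zero set in case (a), or the point of infinite-order vanishing in case (b). Fix a closed ball $K_0\subset\Omega$. Let $K$ be its union with a polygonal path in $\Omega$ from its center to $x_*$.

Put $B=2e^{16+2\Lambda}$. Choose an integer $A\ge2$ with $e^{A/8\Lambda}\ge(2AB)^{1/2}$. For a small $\gamma>0$, set
$$N_j=A^j,\qquad d_j=\gamma/j,\qquad T_j=d_j^2/N_j.$$
Call $x$ *$j$-good* if $\|u(T_j)\|_{L^2(B(x,d_j))}\le e^{-N_j}$.

We apply Proposition 4.1 with $N=N_j$ and $t_1=BT_j$. For large $j$,
$$Nt_1\log^2(N/t_1)\le9B\gamma^2\log^2A\le\kappa,$$
provided $\gamma$ is small.

Suppose that, for some $\sigma\le t_0\le T_j$, the second condition in (4.1) holds and
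$$(t_1/t_0)^{N/2}\mathcal H_{2R}(t_0)\le C.\tag{5.1}$$
Taking $t=T_j+\sigma$ in (4.2) gives, for large $j$,
$$\|u(T_j)\|_{L^2(B(x_0,2d_j))}\le Ce^{(2+\Lambda/2)N}(2/B)^{N/4}=Ce^{-2N}\le e^{-N}.$$
So every point within distance $d_j$ of $x_0$ is $j$-good. We use this in three situations.

1. *The point $x_0\in K$ is $(j+1)$-good.* Take $\sigma=0$ and $t_0=T_{j+1}$. Then $t_1/t_0\le2AB$. Splitting the integral at $|x-x_0|=d_{j+1}$ gives $\mathcal H_{2R}(t_0)\le Ce^{-AN/8\Lambda}$, so (5.1) holds. The sum in (4.1) has boundedly many terms, and each tends to zero as $j\to\infty$.

2. *Case (a), with $x_0=x_*$.* Take $\sigma=t_0=T_{j+1}$ and argue in the same way.

3. *Case (b), with $x_0=x_*$.* Take $\sigma=t_0\to0$ with $j$ fixed. Infinite-order vanishing gives (5.1). All but boundedly many of the time intervals in (4.1) lie in $[\frac12e^{-4i-4},e^{-4i}]$, and all lie in $[0,t_1]$. By (1.2), the sum in (4.1) tends to zero as $j\to\infty$, uniformly in $t_0$.

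Hence $x_*$ is $j$-good for all large $j$, and goodness spreads along $K$ by a distance $d_j$ when the index drops from $j+1$ to $j$.

Since $\sum d_j=\infty$, we may start from an index high enough to reach all of $K_0$. Thus every point of $K_0$ is $j$-good for all large $j$. Covering $K_0$ by $O(j^n)$ balls gives
$$\|u(T_j)\|_{L^2(K_0)}\le Cj^{n/2}e^{-N_j}\to0.$$
So $u(0)=0$ on $K_0$, and $K_0$ was arbitrary. $\square$

## 6. Proof of Theorem 2

It suffices to take $n=2$, with coordinates $(x,y)$. Reversing time, we work with
$$P=\partial_t-\partial_x^2-2b(t)\partial_x\partial_y-\partial_y^2.$$
Constants may now depend on $\beta$, and $o(\cdot)$ refers to $j\to\infty$.

### The coefficient

Choose $0<\lambda<3\beta-2$, with $\lambda>1$ if $\beta>1$. Put $\gamma=3(\beta-\lambda)/4$. Then $\lambda+2\gamma>1$, so we may fix $1<\alpha<\alpha'<\lambda+2\gamma$. Define
$$k_j=100^j,\qquad\ell_j=j^\lambda,\qquad\omega_j=k_j^{3/2}j^\gamma,\qquad\varepsilon_j=\frac{\ell_j\omega_j}{k_j^2}=\omega_j^{-1/3}j^\beta,$$
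$$M_j=k_jj^{\alpha'},\qquad r_j=(2\ell_j/M_j)^{1/2}.$$
The choice of $\alpha$ and $\alpha'$ gives
$$k_j/\omega_j=o(r_j),\qquad k_jj^\alpha r_j^2=o(\ell_j).\tag{6.1}$$

Let
$$b(t)=\sum_{j\ge j_0}\varepsilon_j\sin\omega_jt,$$
where $j_0$ is so large that $\sum_{j\ge j_0}\varepsilon_j\le\frac12$. Summing $\varepsilon_j\min(2,\omega_j|t-t'|)$ shows that $b$ has the required modulus of continuity. Write $b_{<j}$ for the partial sum over indices below $j$.

### The decay profile

For (a), put $\vartheta=1$ and work in $\{t\le0\}\setminus\{t=0,\ x\ge0\}$. For (b), put $\vartheta=0$ and work in $\{x<0\}$.

Let $k(t,x)>1$ be the unique solution of
$$x+\vartheta kt+(\log k)^{1-\alpha}=0,\tag{6.2}$$
and put
$$\Phi=kx+\tfrac12\vartheta k^2t+\int_e^k(\log z)^{1-\alpha}dz.$$
Differentiation gives
$$\Phi_x=k,\qquad\Phi_t=\tfrac12\vartheta k^2,\qquad0<k_x\lesssim k\log^\alpha k,\qquad k_t=\vartheta kk_x.\tag{6.3}$$
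By (6.2) and integration by parts,
$$\Phi\ge-e+(\alpha-1)\int_e^k(\log z)^{-\alpha}dz\ge\sqrt k$$
for large $k$.

Moreover $k\to\infty$ at the excluded boundary points, which include the origin. We restrict to a small box about the origin, with $|y|\le1$. Then all indices $j$ occurring below are large.

### Exact wave packets

A rectangle $R$ of *level $j$* has center $(t_R,x_R)=(\pi m/\omega_j,\ lr_j)$, with $m,l\in\mathbb Z$. In the coordinates
$$\theta=\omega_j(t-t_R),\qquad X=(x-x_R)/r_j,$$
it is $\{|\theta|\le\pi,\ |X|\le2\}$. Its *core* is $\{|\theta|\le\pi/2,\ |X|\le1/2\}$.

Keep those rectangles of level $j$ whose core meets $\{3k_j\le k<3k_{j+1}\}$ within the box. Their cores cover the working region.

By (6.3), $k=(1+o(1))k_R$ on $R$, where $k_R=k(t_R,x_R)$. When $\vartheta=1$, this and all statements involving $\Phi$ refer to $t\le0$. Consequently, overlapping rectangles have levels differing by at most one, and each rectangle meets boundedly many others. There are $k_j^{O(1)}$ rectangles of level $j$.

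For a parameter $p_R\in[1,1.01]$, choose real $\xi,\eta$ with
$$2\xi\eta=(-1)^mp_Rk_j^2,\qquad\xi^2+\eta^2=(1+\tfrac\vartheta2)k_R^2-2\xi\eta\,b_{<j}(t_R).\tag{6.4}$$
This is possible because $k_R\ge(3-o(1))k_j$. We have $|\xi|+|\eta|\approx k_j$ and $|\xi^2-\eta^2|\approx k_j^2$. Put
$$\tau=t-t_R,\qquad\zeta=-k_R+i\xi,\qquad z=x-x_R+2i\eta\int_{t_R}^tb,$$
$$u_R=e^{-\Phi(t_R,x_R)+i\eta y-\eta^2\tau}\,(1+2M_j\tau)^{-1/2}\exp\Big(\zeta z+\zeta^2\tau-\frac{M_j(z+2\zeta\tau)^2}{2(1+2M_j\tau)}\Big).$$
The product of the last two factors solves $G_\tau=G_{zz}$. Hence $Pu_R=0$ exactly.

**Lemma 6.1.** *On $R$,*
$$|u_R|=e^{-\Phi+\ell_j(F_R+o(1))},\qquad\frac{\nabla u_R}{u_R}=\big(-k_R+i\xi+o(k_j),\ i\eta\big).\tag{6.5}$$
*Here $F_R$ is uniformly Lipschitz in $(\theta,X)$. It satisfies $F_R\ge-1.33$ on the core and $F_R\le-1.92$ on $\partial R$.*

*Proof.* By (6.1), $z+2\zeta\tau=r_j(X+o(1))$. Also $M_j\tau=o(1)$. So the quadratic term in the exponent is $-\ell_jX^2+o(\ell_j)$. The gradient formula follows from $M_jr_j=o(k_j)$.

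By (6.3) and (6.1), $\Phi$ differs from its linearization at the center by $o(\ell_j)$. Using (6.4), we obtain (6.5) with
$$F_R=-X^2-(-1)^mp_R\frac{\omega_j}{\varepsilon_j}\int_{t_R}^t\big(b(t')-b_{<j}(t_R)\big)\,dt'.$$
The integrand is $O(\varepsilon_j)$, which gives the Lipschitz bound.

The $j$-th term of $b$ contributes $-p_R(1-\cos\theta)$. For the other terms, use
$$\sum_{i<j}\varepsilon_i\omega_i=\big(\tfrac1{99}+o(1)\big)\varepsilon_j\omega_j,\qquad\sum_{i>j}\frac{\varepsilon_i}{\omega_i}=\big(\tfrac1{9999}+o(1)\big)\frac{\varepsilon_j}{\omega_j}.$$
These give
$$|F_R+X^2+1-\cos\theta|\le0.02+1.01\Big(\frac{\pi^2}{198}+\frac2{9999}\Big)+o(1)<0.08.\qquad\square$$

Thus each packet can be cut off where it is exponentially smaller than another packet.

In both constructions below, the glued function $u$, its time derivative, and each spatial derivative are $O(k^Ce^{C\ell_j-\Phi})$. Since $\Phi\ge\sqrt k$, they extend continuously by zero to the excluded set. It remains to prevent cancellation between packets where the cutoff errors occur.

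### Proof of (a)

We make two preliminary choices.

*Directions.* The polar angle $\phi$ of $(\xi,\eta)$ satisfies $\sin2\phi=2\xi\eta/(\xi^2+\eta^2)$. By (6.4), the derivative of this quantity in $p_R$ is bounded away from zero. Each rectangle has boundedly many neighbors. So we can choose the $p_R$ successively, in such a way that overlapping rectangles satisfy
$$|\xi\eta'-\xi'\eta|\gtrsim k_j^2.$$
Take the real part of the determinant of the two vectors in (6.5). It follows that, for any constants $c,c'$,
$$|\nabla(cu_R+c'u_{R'})|\gtrsim k_j\big(|cu_R|+|c'u_{R'}|\big)\quad\text{on }R\cap R'.\tag{6.6}$$

*Amplitudes.* We claim that there are $\kappa_0\in(0,0.1)$ and numbers $\sigma_R\in[0,0.01]$ with the following property. At no point of any $\partial R$ do three of the functions $F_{R'}+\sigma_{R'}$ defined there lie in an interval of length less than $\kappa_0$.

To see this, choose the $\sigma_R$ independently and uniformly. Cover $\partial R$ by $O(1/\kappa_0)$ pieces of diameter $\kappa_0$ in $(\theta,X)$. By the Lipschitz bound, a given triple violates the property on a given piece with probability $O(\kappa_0^2)$. So failure on $\partial R$ has probability $O(\kappa_0)$.

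Each failure event shares variables with only boundedly many others. For small fixed $\kappa_0$, the Lovász local lemma [EL] shows that any finite family of these events can be avoided. The events are open, so compactness proves the claim.

Now let $\chi_R(t,x)$ be a smooth cutoff supported in $R$. Let it equal $1$ outside a boundary strip of fixed width $\ll\kappa_0$ in $(\theta,X)$. Put
$$u=\sum_R\chi_R\,e^{\ell_j\sigma_R}u_R,$$
where $j$ is the level of $R$. Then $Pu$ is supported in the strips. On a strip of level $j$, Lemma 6.1 gives
$$|Pu|\lesssim(\omega_j+k_j/r_j)\,e^{-\Phi-1.8\ell_j}\lesssim k_j^{3/2}j^Ce^{-\Phi-1.8\ell_j}.$$

At a point of this strip, the maximum of the functions $F_{R'}+\sigma_{R'}$ is at least $-1.33$. At most two of them are within $\kappa_0/2$ of the maximum, and their cutoffs equal $1$ nearby. All other packets are smaller than the largest by a factor $e^{-\kappa_0\ell_j/3}$. By (6.5) and (6.6),
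$$|\nabla u|\gtrsim k_je^{-\Phi-1.4\ell_j}.$$

Define $W_1=Pu\,\overline{\nabla u}/|\nabla u|^2$ on the strips, and $W_1=0$ elsewhere. Then $Pu=W_1\cdot\nabla u$, and
$$|W_1|^2\lesssim k_jj^Ce^{-0.8\ell_j}\lesssim\frac k{\log^2k}.$$
By (6.2), $k\le1/|t|$ in the box. Hence
$$\|W_1(t)\|_\infty^2\lesssim\frac1{|t|\log^2|t|},$$
which is integrable.

Finally, $u(0,x,y)=0$ for $x\ge0$. On the other hand $\nabla u\ne0$ on the strips, which meet $\{t=0\}$ arbitrarily close to the origin. This proves (a).

### Proof of (b)

Now $\lambda>1$, so every fixed power of $k_j$ is $e^{o(\ell_j)}$. Take $p_R=1$. Let $u_R'$ be the packet obtained by interchanging $\xi$ and $\eta$. It has the same profile $F_R$.

Put $w_j=e^{-\ell_j/10}$. This time let the boundary strip of $\chi_R$ have Euclidean width $w_j$. Choose $c_R,c_R'$ independently and uniformly in the unit disc, and set
$$u=\sum_R\chi_R\operatorname{Re}(c_Ru_R+c_R'u_R'),\qquad\mathbf ju=(u,\nabla u)\in\mathbb R^3.$$

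In $(t,x,y)$-space, the strips of level $j$ are $w_j$-neighborhoods of two-dimensional surfaces. They can be covered by $w_j^{-2}e^{o(\ell_j)}$ balls of radius $w_j$ centered in them.

Fix such a ball, with center $z_0$. Let $\mathcal A$ be the largest modulus at $z_0$ of a packet whose rectangle contains $z_0$. By Lemma 6.1, $\mathcal A\ge e^{-\Phi(z_0)-1.4\ell_j}$. Any packet whose cutoff varies on the ball has modulus $O(e^{-\ell_j/2}\mathcal A)$ there. Therefore, throughout the ball,
$$|Pu|\le w_j^{-2}e^{-\ell_j/2+o(\ell_j)}\mathcal A,\qquad|\mathbf ju-\mathbf ju(z_0)|\le w_je^{o(\ell_j)}\mathcal A.\tag{6.7}$$

Let $R$ be a rectangle attaining $\mathcal A$. Then $\chi_R=1$ near $z_0$, and both its packets have modulus $\mathcal Ae^{o(\ell_j)}$ at $z_0$. Condition on the coefficients of all other rectangles.

After dividing by the values of the packets, the real and imaginary parts of their jets include the vectors
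$$(1,-k_R+o(k_j),0),\qquad(0,\xi+o(k_j),\eta),\qquad(0,\eta+o(k_j),\xi).$$
Their determinant is $\xi^2-\eta^2+o(k_j^2)$, which has modulus at least $1$. So $\mathbf ju(z_0)$ has a probability density bounded by $\mathcal A^{-3}e^{o(\ell_j)}$. It follows that
$$\mathbb P\big(|\mathbf ju(z_0)|\le w_j^{5/6}\mathcal A\big)\le w_j^{5/2}e^{o(\ell_j)}.$$

The sum of these probabilities over all balls is at most $\sum_jw_j^{1/2}e^{o(\ell_j)}$. This is less than $1$ if the box is small. Fix coefficients avoiding all these events. By (6.7), on the closed strips of level $j$,
$$\mathbf ju\ne0,\qquad|Pu|\le e^{-\ell_j/5}|\mathbf ju|.$$

Define
$$(V,W_1)=\frac{Pu}{|\mathbf ju|^2}\,\mathbf ju$$
on the strips, and $(V,W_1)=0$ elsewhere. These functions are real and continuous, and they tend to zero as $x\to0^-$. After extension by zero to $x\ge0$, we have $Pu=Vu+W_1\cdot\nabla u$.

For every $t$, the strips contain points $(t,x,0)$ with $x\to0^-$. Hence $0\in\operatorname{supp}u(t)$. This proves (b). $\square$
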